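\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spanop}{span}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title{Ground state uniqueness and nondegeneracy for the Chern--Simons--Schr\"odinger equation beyond self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

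\begin{document}
\maketitle

\begin{abstract}
We prove that, for every coupling $g>1$, the ground state of the mass-critical Chern--Simons--Schr\"odinger equation is unique up to phase rotations, translations and dilations, and that it is nondegenerate. No symmetry is assumed. Uniqueness and nondegeneracy also hold in each equivariant class of nonnegative vorticity. As a consequence, we determine the optimizers of the magnetic Gagliardo--Nirenberg inequality for almost-bosonic anyons in the whole range $0<\beta<2$. The proof writes the energy as a sum of squares in the cumulative mass variable.
\end{abstract}

\section{Introduction and main results}\label{Sec1}

We consider the stationary Chern--Simons--Schr\"odinger equation in the Coulomb gauge,
\begin{equation}\label{eq1.1}
-D_u\cdot D_uu+A_0[u]u+\omega u=g|u|^2u\qquad\text{in }\R^2.
\end{equation}
Here $D_u=\nabla+iA[u]$ and, with $x^\perp=(-x_2,x_1)$,
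\[
A[u]=-\frac1{4\pi}\frac{x^\perp}{|x|^2}*|u|^2,\qquad
A_0[u]=\frac1{2\pi}\sum_{j=1}^2\frac{(x^\perp)_j}{|x|^2}*\Ima(\overline uD_uu)_j .
\]
The magnetic field $\curl A[u]=-|u|^2/2$ is generated by the density itself. Solutions of \eqref{eq1.1} give the solitary waves $e^{i\omega t}u$ of the flow
\begin{equation}\label{eq1.2}
i\partial_t\phi+D_\phi\cdot D_\phi\phi-A_0[\phi]\phi+g|\phi|^2\phi=0
\end{equation}
of Jackiw and Pi \cite{JP1990}. The conserved mass and energy are
\[
M(u)=\int_{\R^2}|u|^2,\qquad
E_g(u)=\int_{\R^2}|D_uu|^2-\frac g2\int_{\R^2}|u|^4 .
\]
The dilation $\lambda u(\lambda\,\cdot)$ preserves $M$ and multiplies $E_g$ and $\omega$ by $\lambda^2$, so the problem is mass-critical.

At the self-dual coupling $g=1$, the energy is a perfect square and its zeros are explicit solutions of Liouville's equation. For $g>1$ the energy takes negative values, and no such reduction is available. The solitary wave of least mass should then play the role that the ground state of the cubic Schr\"odinger equation plays through the theorems of Weinstein \cite{Weinstein1983} and Kwong \cite{Kwong1989}. Standing waves were constructed by Byeon, Huh and Seok \cite{BHS2012,BHS2016}. Liu and Smith \cite{LS2016} showed that the least mass of an equivariant standing wave is the scattering threshold for equivariant solutions of \eqref{eq1.2}. As far as we know, uniqueness of these waves for $g>1$ has remained open, even in the radial class, and so has the symmetry of the ground state. In this paper we settle both questions.

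Two features obstruct the usual arguments. First, the gauge interaction of a radial function is repulsive, so concentrating its mass increases that part of the energy. A nonradial function can also screen its own field by forming vortices. Second, the radial equation is a fourth-order system whose effective potential decreases with the radius, so the uniqueness theorems for scalar equations do not apply directly.

The Hardy--Littlewood--Sobolev inequality gives $\|A[u]\|_4\le C\|u\|_{8/3}^2$. Hence $E_g$ is a continuous real polynomial on $H^1=H^1(\R^2;\C)$, and \eqref{eq1.1} is the equation for critical points of $E_g+\omega M$. A \emph{standing wave} is a nonzero $u\in H^1$ that solves \eqref{eq1.1} for some $\omega\in\R$. A \emph{ground state} is a standing wave of least mass. Standing waves have zero energy by Lemma~\ref{Lem3.2}. At a fixed frequency $\omega>0$, least mass is therefore the same as least action. At a standing wave $u$ we write
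\[
q[f]=\frac12\frac{\mathrm d^2}{\mathrm d\varepsilon^2}\Big|_{\varepsilon=0}(E_g+\omega M)(u+\varepsilon f)
\]
for the Hessian, and $q[\cdot,\cdot]$ for its real bilinear form. The real $L^2$ pairing is denoted by $\ip\cdot\cdot$.

\begin{theorem}\label{Thm1.1}
For every $g>1$, equation \eqref{eq1.1} with $\omega=1$ has a positive, radial, strictly decreasing solution $Q_g$ with the following properties. Put $M_g=M(Q_g)$.
\begin{enumerate}
\item[(i)] If $u\in H^1$ and $0<M(u)\le M_g$, then $E_g(u)\ge0$. Equality holds if and only if
\begin{equation}\label{eq1.3}
u=e^{i\alpha}\lambda Q_g(\lambda(\cdot-x_0)),\qquad \alpha\in\R,\quad\lambda>0,\quad x_0\in\R^2.
\end{equation}
The ground states are exactly the functions \eqref{eq1.3}.
\item[(ii)] The Hessian at $Q_g$ has Morse index one on $H^1$, and
\[
\ker q=\spanop_\R\{iQ_g,\ \partial_{x_1}Q_g,\ \partial_{x_2}Q_g\}.
\]
\end{enumerate}
\end{theorem}

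Much of the dynamical theory is carried out in the equivariant classes
\[
H^1_m=\{u\in H^1:\ u=e^{im\varphi}v(r)\},
\]
where $(r,\varphi)$ are polar coordinates. Each class has its own ground state.

\begin{theorem}\label{Thm1.2}
For every $g>1$ and every integer $m\ge0$, equation \eqref{eq1.1} with $\omega=1$ has a solution $U=e^{im\varphi}Q_{m,g}(r)$, with $Q_{m,g}(r)>0$ for $r>0$, that has the following properties.
\begin{enumerate}
\item[(i)] If $u\in H^1_m$ and $0<M(u)\le M(U)$, then $E_g(u)\ge0$. Equality holds if and only if $u=e^{i\alpha}\lambda U(\lambda\,\cdot)$ with $\alpha\in\R$ and $\lambda>0$. These functions are exactly the standing waves of least mass in $H^1_m$.
\item[(ii)] The restriction to $H^1_m$ of the Hessian at $U$ has Morse index one and kernel $\R\,iU$.
\end{enumerate}
Moreover, $Q_{0,g}=Q_g$.
\end{theorem}

In particular, the standing waves of least mass have positive frequency and decay exponentially, unlike the self-dual solitons. The theorems concern waves of least mass. We make no claim about positive solutions of larger mass, or about the classes with $m<0$.

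The same energy describes almost-bosonic anyons in the average-field approximation \cite{LR2015}. In that setting one fixes the flux $\beta>0$ and asks for the best constant
\begin{equation}\label{eq1.4}
\gamma_*(\beta)=\inf_{u\in H^1,\ M(u)=1}
\frac{\int_{\R^2}|(\nabla+4\pi i\beta A[u])u|^2}{\int_{\R^2}|u|^4}.
\end{equation}
Ataei, Lundholm and Nguyen \cite{ALN2024} proved that $\gamma_*(\beta)=2\pi\beta$ for $\beta\ge2$. In that range they showed that optimizers exist exactly when $\beta$ is an even integer, and classified them. For $0<\beta<2$ they obtained upper and lower bounds. Theorem~\ref{Thm1.1} determines the optimizers in this remaining range.

\begin{corollary}\label{Cor1.3}
The map $g\mapsto M_g$ is a decreasing homeomorphism from $(1,\infty)$ onto $(0,8\pi)$. Given $0<\beta<2$, define $g$ by $M_g=4\pi\beta$. Then
\[
\gamma_*(\beta)=2\pi\beta g>2\pi\beta,
\]
and the optimizers in \eqref{eq1.4} are exactly the functions \eqref{eq1.3} divided by $M_g^{1/2}$.
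\end{corollary}

There is also a Weinstein-type energy bound without symmetry. If $0<M(u)<M_g$ and $g'>g$ is defined by $M_{g'}=M(u)$, then
\[
E_g(u)\ge\Bigl(1-\frac g{g'}\Bigr)\int_{\R^2}|D_uu|^2 .
\]

Our starting point is an idea of Gu and Yang \cite{GY2026}, who proved uniqueness and nondegeneracy for the mass-critical Hartree equation. They describe a radial perturbation $y\perp Q$ by its cumulative mass $F_y$. Because the problem is mass-critical, the cumulative mass $F_Z$ of the dilation mode $Z$ is positive and vanishes at both ends. They then express the Hessian through
\[
k=(F_y/F_Z)',
\]
and pass from nondegeneracy to uniqueness by continuation in the dimension.

For \eqref{eq1.1}, the cumulative mass is the magnetic flux, and this substitution has an exact nonlinear form. Given a radial function $v$, let $e^{\tau(t)}$ be the radius within which $Q$ has the mass that $v$ has within the radius $e^t$. The dilates of $Q$ are characterized by $\tau'=1$, and the linearization of $\tau'-1$ is the variable $k$. Proposition~\ref{Prop3.1} writes $E_g(v)$ as the integral of a square plus a weighted integral of $(\tau'-1)^2$. Thus any solution $Q$ whose weight is positive is the unique minimizer, and no continuation is needed. We construct such a solution by shooting on the sign of the weight.

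To remove the symmetry assumption, we use that the flux through a superlevel set of $|u|$ is determined by the mass of that set, however many vortices $u$ has. The resulting comparison with the rearrangement of $|u|$ has an error term. This error is a fraction of the square in Proposition~\ref{Prop3.1}, and the fraction is smaller than one.

We now relate these results and tools to earlier work. Blow-up for \eqref{eq1.2} goes back to Berg\'e, de Bouard and Saut \cite{BBS1995}. Li and Liu \cite{LL2022} classified the equivariant threshold solutions in the self-dual case and obtained a partial result for $g>1$. The self-dual dynamics is understood in much more detail \cite{KK2023,KKO2022}; that analysis starts from the explicit soliton and its linearization. Theorems~\ref{Thm1.1} and \ref{Thm1.2} provide the corresponding elliptic information for all $g>1$.

Comparing a function with an optimizer by matching masses is the radial case of the transport method of Cordero-Erausquin, Nazaret and Villani \cite{CNV2004}. The total derivative in Section~\ref{Sec3} is a calibration in the classical sense. The function $K$ in Section~\ref{Sec2} is adapted from the generalized Pohozaev identity of Shioji and Watanabe \cite{SW2013}. The use of the flux through level sets comes from Erd\H os's Faber--Krahn inequality for a constant magnetic field \cite{Erdos1996}. The only nonstandard external result used in the proofs is the theorem of Brothers and Ziemer, which is recalled in Section~\ref{Sec4}.

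Section~\ref{Sec2} constructs the comparison profile. Section~\ref{Sec3} proves the energy identity and equivariant uniqueness. Section~\ref{Sec4} treats functions without symmetry. Section~\ref{Sec5} determines the linearized kernels, and Section~\ref{Sec6} proves Corollary~\ref{Cor1.3}.

\section{The radial family and the comparison profile}\label{Sec2}

Fix $g>1$ and an integer $m\ge0$. From now on $t=\log r$, and a dot denotes $\partial_t=r\partial_r$. For $e^{im\varphi}v\in H^1_m$, put
\[
h_v=-m+\frac12\int_0^r|v(s)|^2s\dd s .
\]
We abbreviate $E_g(e^{im\varphi}v)$ and $M(e^{im\varphi}v)$ by $E_g(v)$ and $M(v)$. Then
\begin{equation}\label{eq2.1}
E_g(v)=2\pi\int_\R\Bigl(|\dot v|^2+h_v^2|v|^2-\frac g2r^2|v|^4\Bigr)\dd t,\qquad
M(v)=4\pi\bigl(h_v(\infty)+m\bigr).
\end{equation}
For a real profile $u$, with $h=h_u$ and $W=\omega+A_0$, equation \eqref{eq1.1} becomes
\begin{equation}\label{eq2.2}
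\ddot u=(h^2+r^2W-gr^2u^2)u,\qquad \dot h=\tfrac12r^2u^2,\qquad \dot W=-hu^2,
\end{equation}
together with $W(\infty)=\omega$.

For $\xi\in\R$, we solve \eqref{eq2.2} with $u\sim r^m$, $h\to-m$ and $W\to\xi$ as $r\downarrow0$. Writing $u=r^m\phi$ gives
\[
\phi''+\frac{2m+1}r\phi'=\Bigl(W+\frac{h^2-m^2}{r^2}-gu^2\Bigr)\phi,\qquad\phi(0)=1,\quad\phi'(0)=0.
\]
The integral form of this problem is a contraction on a short interval. We obtain a unique solution, depending continuously on $(g,\xi)$. It satisfies $\phi=1+O(r^2)$, $\phi'=O(r)$ and $W=\xi+O(r^2)$, locally uniformly in the parameters.

While $u>0$, define
\begin{equation}\label{eq2.3}
\begin{gathered}
S=r^2u^2,\qquad\theta=-\dot u/u,\qquad\sigma=\theta-h,\qquad X=h^2+r^2W,\\
H=\theta^2-X+\tfrac g2S,\qquad K=H-\tfrac23\theta+\tfrac29,\qquad N=X-3h^2+\tfrac29 .
\end{gathered}
\end{equation}
From \eqref{eq2.2} we get $\dot X=2r^2W=2(X-h^2)$ and
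\begin{equation}\label{eq2.4}
\dot h=\tfrac12S,\qquad\dot S=2(1-\theta)S,\qquad
\dot\theta=H+\tfrac g2S,\qquad\dot\sigma=H+\tfrac{g-1}2S.
\end{equation}
Differentiating $H$ and eliminating $r^2W$ gives
\begin{equation}\label{eq2.5}
\dot H=2\theta H+gS-2r^2W=2(\theta+1)H-2(\theta^2-h^2).
\end{equation}
Substituting $\frac g2S=H-\theta^2+X$ in $\dot K=\dot H-\frac23\dot\theta$ gives $\dot K=(2\theta+\frac23)K-\frac23N$. Consequently,
\begin{align}
\partial_t(u^2H)&=S(gu^2-2W),\label{eq2.6}\\
\partial_t(r^{-2}u^2H)&=-2r^{-2}u^2(\theta^2-h^2),\label{eq2.7}\\
\partial_t(r^{-2/3}u^2K)&=-\tfrac23r^{-2/3}u^2N.\label{eq2.8}
\end{align}
As $r\downarrow0$, we have $\theta=-m+O(r^2)$ and $\sigma,H=O(r^2)$. If $m=0$, then
\begin{equation}\label{eq2.9}
H=(g/2-\xi)r^2+O(r^4).
\end{equation}

The solution cannot blow up while $u>0$. Indeed, $\dot X\le2X$ bounds $X$ from above on bounded $t$-intervals. The inequality $\ddot u\le Xu$ then bounds $u$, and hence also $h$, $W$ and $\dot u$. Let $T\in\R\cup\{\infty\}$ be the first value of $t$ at which $u$ vanishes. If $T<\infty$, then $\dot u(T)<0$ and the solution continues past $T$. The functions $u^2H$ and $u^2K$ are polynomials in $(u,\dot u,h,W,r)$, and both equal $\dot u(T)^2$ at $T$.

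Let $\Bcal$ be the set of $\xi$ for which there is a $t<T$ such that
\[
h(t)>0\ \text{ and }\ H(t)<0,\qquad\text{or}\qquad h(t)<0\ \text{ and }\ K(t)<0.
\]
Put $\Acal=\{\xi\notin\Bcal:T<\infty\}$.

\begin{lemma}\label{Lem2.1}
Let $\xi\notin\Bcal$. On $(-\infty,T)$, we have $\sigma>0$ and $H>0$ wherever $h\ge0$, and $K>0$ wherever $h<0$. If $T<\infty$, then $K>0$ also where $h=0$. If $m=0$, then $\xi<g/2$.
\end{lemma}

\begin{proof}
Suppose first that $m=0$. Then $h>0$ and $H\ge0$ throughout. By \eqref{eq2.4}, $\sigma$ increases strictly from its limit $0$, so $\theta>h>0$. By \eqref{eq2.7}, the nonnegative function $r^{-2}u^2H$ is strictly decreasing. It is therefore positive, and so is its limit $g/2-\xi$ at $r=0$.

Let $m\ge1$, and suppose that $h$ vanishes at some $t_*<T$. Then $H\ge0$ on $[t_*,T)$. We claim that $\sigma(t_*)>0$. Otherwise, since $\dot\sigma(t_*)>0$, there is a maximal nonempty interval $(t_1,t_*)$ on which $\sigma<0$. On this interval $\theta<h<0$, so \eqref{eq2.7} and $H(t_*)\ge0$ give $H>0$. Thus $\sigma$ is increasing there and has a negative limit at $t_1$. This contradicts maximality if $t_1$ is finite, and $\sigma(-\infty)=0$ otherwise. The claim follows. The argument used for $m=0$ now gives $\sigma>0$ and $H>0$ on $[t_*,T)$.

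Where $h<0$, we know that $K\ge0$. At a zero of $K$, the function $r^{-2/3}u^2K$ has a minimum, so \eqref{eq2.8} gives $N=0$ and $\dot N\le0$. On the other hand, $K=0$ means that
\[
X=(\theta-\tfrac13)^2+\tfrac19+\tfrac g2S>\tfrac19 .
\]
Then $N=0$ gives $h^2>1/9$, and
\[
\dot N=2(X-h^2)-3hS=4h^2-\tfrac49-3hS>0.
\]
This contradiction proves that $K>0$ where $h<0$.

Finally, suppose that $t_*<T<\infty$, and put $B=H-\frac23\sigma+\frac29$. Then $B(t_*)=K(t_*)$. At a zero of $B$ in $[t_*,T)$, equations \eqref{eq2.4} and \eqref{eq2.5} give
\[
\dot B\le(2\theta+\tfrac43)(\tfrac23\sigma-\tfrac29)-2\sigma(\sigma+2h)
=-\tfrac23(\sigma-\tfrac13)^2-\tfrac29-\tfrac83h\sigma-\tfrac49h<0 .
\]
If $B(t_*)\le0$, it follows that $B<0$ on $(t_*,T)$. This is impossible, because $u^2B\to\dot u(T)^2>0$ as $t\uparrow T$.
\end{proof}

\begin{lemma}\label{Lem2.2}
The sets $\Acal$ and $\Bcal$ are open and nonempty.
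\end{lemma}

\begin{proof}
The set $\Bcal$ is open by continuous dependence. Let $\xi\in\Acal$. By Lemma~\ref{Lem2.1}, on $(-\infty,T]$ we have $u^2H>0$ where $h\ge0$, and $u^2K>0$ where $h\le0$. On each compact interval, these strict inequalities and the transversal zero at $T$ persist for nearby parameters. Near $r=0$ the required inequality holds uniformly. For $m\ge1$ this is because $h\to-m$ and $K\to\frac23m+\frac29$. For $m=0$ it follows from \eqref{eq2.9} and $\xi<g/2$. Thus $\Acal$ is open.

For large $|\xi|$, set
\[
r=|\xi|^{-1/2}\varrho,\qquad u=|\xi|^{-m/2}\widetilde u,\qquad W=|\xi|\widetilde W,\qquad\varepsilon=|\xi|^{-m-1}.
\]
The system becomes
\[
\ddot{\widetilde u}=(h^2+\varrho^2\widetilde W-g\varepsilon\varrho^2\widetilde u^2)\widetilde u,\qquad
\dot h=\tfrac12\varepsilon\varrho^2\widetilde u^2,\qquad\dot{\widetilde W}=-\varepsilon h\widetilde u^2 ,
\]
with $\widetilde W=\pm1$ at $\varrho=0$. As $\xi\to\pm\infty$, we have $h\to-m$ and $\widetilde W\to\pm1$ on bounded $\varrho$-intervals. The function $\widetilde u$ converges to a positive multiple of the Bessel function $I_m$ or $J_m$, respectively.

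Let $\xi$ be large and negative. Then $T<\infty$, and $W<0$ up to $T$. If $m=0$, equation \eqref{eq2.6} shows that $u^2H$ increases from $0$. If $m\ge1$, then $h<-1/2$ and $N=r^2W-2h^2+\frac29<0$ up to $T$. By \eqref{eq2.8}, $r^{-2/3}u^2K$ increases from $0$. In both cases $\xi\in\Acal$.

If $m=0$, every $\xi>g/2$ belongs to $\Bcal$ by \eqref{eq2.9}. If $m\ge1$, the limiting solution for $\xi\to+\infty$ has $N=\varrho^2-2m^2+\frac29$ and grows exponentially. By \eqref{eq2.8}, its function $K$ is eventually negative. Hence all large $\xi$ belong to $\Bcal$.
\end{proof}

The sets $\Acal$ and $\Bcal$ are disjoint, so they do not cover $\R$. For a solution of \eqref{eq2.2}, define
\begin{equation}\label{eq2.10}
c=0\quad\text{if }m=0,\qquad\qquad c=\frac S{4(h+m)}\quad\text{if }m\ge1.
\end{equation}

\begin{proposition}\label{Prop2.3}
Let $\xi\notin\Acal\cup\Bcal$. Then $u>0$ for all $r>0$, the function $h$ has a finite limit $h_\infty$, and $W$ has a limit $\omega>0$. Moreover, $u'/u\to-\sqrt\omega$ at infinity, $e^{im\varphi}u$ is a standing wave, and
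\begin{equation}\label{eq2.11}
H+c>0\qquad\text{on }\R.
\end{equation}
If $m=0$, then also $0<h<\theta$ on $\R$, and $0<\xi<g/2$.
\end{proposition}

\begin{proof}
By definition, $T=\infty$. If $h$ ever exceeds $2$, then $\theta>2$ from that time on, and $S=O(e^{-2t})$. Thus $h$ is bounded in every case, and $S\in L^1(\R)$. Since $\dot W=-hr^{-2}S$, the function $W$ has a limit $\omega$, and $W-\omega=o(r^{-2})$. Hence
\[
X=\omega r^2+h_\infty^2+o(1).
\]
We also have $\dot\theta\ge\theta^2-X$, and $\theta$ is finite for all $t$. This excludes $\omega<0$.

Suppose that $\omega=0$. The same inequality gives $\limsup_{t\to\infty}\theta\le|h_\infty|$. If $h_\infty>0$, this contradicts the fact that $\sigma$ is eventually positive and increasing. If $h_\infty\le0$, then $h<0$ everywhere, so $W$ increases to $0$ and is negative. By \eqref{eq2.6}, there is $\delta>0$ such that $u^2H\ge\delta$ for $t\ge0$. Then $\dot\theta\ge H\ge\delta/S$ for $t\ge0$. Since $S$ is integrable, $1/S$ is not, and $\theta\to\infty$. This is again a contradiction, so $\omega>0$.

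By \eqref{eq2.7}, the derivative of
\[
r^{-2}u^2H=u'^2-r^{-2}Xu^2+\tfrac g2u^4
\]
is at most $2h^2r^{-4}S$, which is integrable at infinity. Therefore $u$ and $u'$ are bounded for $r\ge1$. Since $u\in L^2(r\dd r)$, it follows that $u\to0$. The function $z=-u'/u$ is finite for all $r$ and solves $z'=z^2-z/r-\omega+o(1)$. It must tend to $\sqrt\omega$ or $-\sqrt\omega$, and $u\to0$ selects the first limit. Thus $u,u',u''$ decay exponentially, and $e^{im\varphi}u$ is an $H^1$ solution of \eqref{eq1.1}.

Inequality \eqref{eq2.11} follows from Lemma~\ref{Lem2.1} wherever $h\ge0$. It remains to consider the interval where $h<0$, which is nonempty only for $m\ge1$. Put $b=\theta+c$. As $r\downarrow0$, we have $c\to m+1$ and $b\to1$. By \eqref{eq2.4},
\[
\dot c=2c(1-b),\qquad\dot b=H+\tfrac g2S+2c(1-b).
\]
The inequality $K>0$ reads $H>\frac23b-\frac23c-\frac29$. At a point where $b=2/3$, it gives $\dot b>2/9$. Hence $b>2/3$ throughout the interval, and
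\[
H+c>\tfrac23b+\tfrac13c-\tfrac29>\tfrac29 .
\]

If $m=0$, then $W$ decreases from $\xi$ to $\omega>0$. The remaining assertions are in Lemma~\ref{Lem2.1}.
\end{proof}

We write $Q$ for a solution given by Proposition~\ref{Prop2.3}, and $h,S,\theta,H,c$ for the associated functions. Replacing $Q$ by $\lambda Q(\lambda\,\cdot)$ translates these functions in $t$ and multiplies $\omega$ by $\lambda^2$. The statements of Sections~\ref{Sec3}--\ref{Sec5} are invariant under this change. The dilate with frequency one is denoted by $Q_{m,g}$, and $Q_g=Q_{0,g}$.

\section{The energy in the cumulative variable}\label{Sec3}

Let $v$ be real, with $e^{im\varphi}v\in H^1_m$ and $0<M(v)\le M(Q)$. Set
\[
t_-=\inf\{t:h_v(t)>-m\},\qquad t_+=\sup\{t:h_v(t)<h_\infty\}.
\]
Either endpoint may be infinite, and $v$ vanishes outside $(t_-,t_+)$. Since $h$ is a diffeomorphism from $\R$ onto $(-m,h_\infty)$, we can define $\tau:(t_-,t_+)\to\R$ by
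\begin{equation}\label{eq3.1}
h(\tau(t))=h_v(t).\qquad\text{Then}\qquad\dot\tau=\frac{r^2v^2}{S(\tau)} .
\end{equation}
In formulas that involve $v$, the functions $h,S,\theta,H,c$ are evaluated at $\tau(t)$, while $r=e^t$.

\begin{proposition}\label{Prop3.1}
With this notation,
\begin{equation}\label{eq3.2}
E_g(v)=2\pi\int_{t_-}^{t_+}\Bigl[\bigl(\dot v+\theta v-c(\dot\tau-1)v\bigr)^2
+\frac{S(H+c)}{r^2}(\dot\tau-1)^2\Bigr]\dd t .
\end{equation}
The second term has integral zero if and only if $|v|=\lambda Q(\lambda\,\cdot)$ for some $\lambda>0$.
\end{proposition}

\begin{proof}
Let $e=\dot v^2+h^2v^2-\frac g2r^2v^4$ be the integrand in \eqref{eq2.1}. Put $p=\dot v+\theta v$ and
\[
\Vcal_0=\theta v^2-\frac{SH}{2r^2},\qquad\Vcal_1=\frac{cS}{2r^2}(\dot\tau-1)^2 .
\]
Both functions are locally absolutely continuous on $(t_-,t_+)$. By \eqref{eq2.4} and \eqref{eq2.5}, the derivative of $SH$ in its own variable is $S(4H-2\theta^2+2h^2)$. Using $v^2=r^{-2}S\dot\tau$, we find
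\[
\begin{aligned}
\partial_t(\theta v^2)&=2\theta v\dot v+\frac{SH}{r^2}\dot\tau^2+\frac g2r^2v^4,\\
-\partial_t\Bigl(\frac{SH}{2r^2}\Bigr)&=\frac{SH}{r^2}(1-2\dot\tau)+(\theta^2-h^2)v^2 .
\end{aligned}
\]
Adding these to $e$ gives
\begin{equation}\label{eq3.3}
e+\dot\Vcal_0=p^2+\frac{SH}{r^2}(\dot\tau-1)^2 .
\end{equation}

Put $a=h_v+m$. If $m\ge1$, then
\[
\Vcal_1=\frac{(r^2v^2-S)^2}{8ar^2},\qquad
\partial_t(r^2v^2-S)=2r^2vp,\qquad\frac{\dot a}a=2c\dot\tau .
\]
Consequently,
\[
\dot\Vcal_1=2c(\dot\tau-1)vp-c^2(\dot\tau-1)^2v^2-\frac{cS}{r^2}(\dot\tau-1)^2 .
\]
This formula is trivially true for $m=0$. Subtracting it from \eqref{eq3.3} shows that $e+\dot\Vcal_0-\dot\Vcal_1$ is the integrand in \eqref{eq3.2}. That integrand is nonnegative, so it suffices to prove that $\Vcal_0$ and $\Vcal_1$ tend to zero at $t_\pm$.

Let $t\uparrow t_+$. The radial Sobolev inequality gives
\[
rv^2\le C\|v\|_{L^2(|x|>r)}\|v'\|_{L^2(|x|>r)}=o\bigl((h_\infty-h)^{1/2}\bigr).
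\]
By Proposition~\ref{Prop2.3}, the functions $\theta(h_\infty-h)^{1/2}$, $S$ and $SH$ are bounded on $\R$ and tend to zero at $+\infty$. Hence $\theta v^2\to0$ and $r^2v^4\to0$. Moreover, either $r\to\infty$ or $\tau\to\infty$, so $r^{-2}SH$ and $r^{-2}S^2$ tend to zero. Since $a$ stays away from zero, both boundary values vanish.

Let $t\downarrow t_-$. Then $\tau\to-\infty$ and $S=O(a)$. If $m=0$, we also have $\theta,H=O(a)$, so $\Vcal_0=O(av^2+a^2r^{-2})$. This tends to zero if $t_-$ is finite. If $t_-=-\infty$, it does so because $v^2\le C|\log r|$ and $a\le Cr^2|\log r|$ for small $r$.

If $m\ge1$, then $v,\dot v\in L^2(\mathrm dt)$, and
\[
\delta(t)=\int_{-\infty}^t(v^2+\dot v^2)\longrightarrow0\qquad(t\downarrow t_-).
\]
We have $v^2\le\delta$ and $a\le r^2\delta$. Applying Cauchy--Schwarz to $(rv)^2=2\int_{-\infty}^t(rv)\,\partial_t(rv)$ gives $(r^2v^2)^2\le16ar^2\delta$. Since $\theta$ and $H$ are bounded near $\tau=-\infty$, both $\Vcal_0$ and $\Vcal_1$ are $O(\delta)$. This proves \eqref{eq3.2}.

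By \eqref{eq2.11}, the second term has integral zero exactly when $\dot\tau=1$ on $(t_-,t_+)$. The function $\tau$ is unbounded near any finite endpoint, so in that case $(t_-,t_+)=\R$ and $\tau=t+\log\lambda$. By \eqref{eq3.1}, this means that $|v|=\lambda Q(\lambda\,\cdot)$. The converse is immediate.
\end{proof}

The following Pohozaev identity is standard. We include a proof that needs no decay assumption.

\begin{lemma}\label{Lem3.2}
Every standing wave satisfies $E_g(u)=0$.
\end{lemma}

\begin{proof}
For $u\in H^1$, we have $A[u]\in L^\infty$ and $A_0[u]\in L^4$. Thus \eqref{eq1.1} gives $u\in H^2$. Let $\chi\in C_c^\infty(\R^2)$ equal one near the origin, and let $\Phi_\varepsilon$ be the flow of $V_R(x)=\chi(x/R)x$. Define $u_\varepsilon$ by
\[
u_\varepsilon\circ\Phi_\varepsilon=(\det\nabla\Phi_\varepsilon)^{-1/2}u .
\]
This is a differentiable curve in $H^1$ with constant mass. Hence $E_g(u_\varepsilon)$ has derivative zero at $\varepsilon=0$.

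Expand
\[
E_g(u)=\int|\nabla u|^2+2A[u]\cdot\Ima(\overline u\nabla u)+|A[u]|^2|u|^2-\frac g2|u|^4,
\]
write the nonlocal terms as double and triple integrals, and change all variables by $\Phi_\varepsilon$. The first and second derivatives of $V_R$ are bounded uniformly for $R\ge1$. The differentiated integrands are therefore dominated by constant multiples of
\[
|\nabla u|^2+|u|^2+|u|^4,\qquad
\frac{|u(x)||\nabla u(x)||u(y)|^2}{|x-y|},\qquad
\frac{|u(x)u(y)u(z)|^2}{|x-y||x-z|}.
\]
These are integrable by the Hardy--Littlewood--Sobolev inequality. As $R\to\infty$, the derivative converges to the one generated by the vector field $x$, which is $-2E_g(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1.2}(i)]
Taking $v=Q$ in \eqref{eq3.2} gives $E_g(Q)=0$. For a complex $v$ with $0<M(v)\le M(Q)$, equations \eqref{eq2.1} and \eqref{eq3.2} give $E_g(v)\ge E_g(|v|)\ge0$. If $E_g(v)=0$, then $|v|$ is a dilate of $Q$. In particular, $v$ does not vanish for $r>0$, and equality in $|\dot v|\ge\bigl|\partial_t|v|\bigr|$ makes its phase constant. By Lemma~\ref{Lem3.2}, this applies to every standing wave in $H^1_m$ with mass at most $M(Q)$.
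\end{proof}

It follows that all solutions given by Proposition~\ref{Prop2.3} for the same $m$ and $g$ have the same mass and are dilates of one another.

\section{Uniqueness without symmetry}\label{Sec4}

In this section $m=0$. For $u\in H^1$, put
\[
J=\frac{\Ima(\overline uD_uu)}{|u|}\quad\text{where }u\ne0,\qquad J=0\quad\text{where }u=0.
\]
We write $\nabla^\perp=(-\partial_2,\partial_1)$.

\begin{lemma}\label{Lem4.1}
Let $\eta:[0,\infty)\to[0,1]$ be a Borel function, and set
\[
G(\ell)=\int_0^\ell\sqrt{1-\eta(s)^2}\dd s,\qquad\Psi(\ell)=\int_0^\ell2\eta(s)s\dd s .
\]
For every $u\in H^1$,
\begin{equation}\label{eq4.1}
\int_{\R^2}|D_uu|^2=\int_{\R^2}|\nabla G(|u|)|^2+\frac12\int_{\R^2}\Psi(|u|)|u|^2
+\int_{\R^2}\bigl|J-\eta(|u|)\nabla^\perp|u|\bigr|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Regard $u=(u_1,u_2)$ as a map into $\R^2$. Almost everywhere,
\[
|D_uu|^2=\bigl|\nabla|u|\bigr|^2+|J|^2,\qquad
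J\cdot\nabla^\perp|u|=\det\nabla u+|u|\,A[u]\cdot\nabla^\perp|u| .
\]
After expanding the last square in \eqref{eq4.1}, we must prove that
\begin{equation}\label{eq4.2}
2\int\eta(|u|)\det\nabla u+\int A[u]\cdot\nabla^\perp\Psi(|u|)=\frac12\int\Psi(|u|)|u|^2 .
\end{equation}
We have $\Psi(|u|)\in W^{1,4/3}$, $A[u]\in L^4$ and $\curl A[u]=-|u|^2/2\in L^4$. Integration by parts shows that the second integral on the left equals the right side.

For the first integral, let $f\in C_c^\infty(\R^2)$, and choose a smooth $F$ with $\partial_1F=f$. If $u\in C_c^\infty$, then
\[
\int f(u)\det\nabla u=\int\nabla^\perp(F(u))\cdot\nabla u_2=0 .
\]
By density, $\int f(u)\det\nabla u=0$ for all $u\in H^1$. Thus the image under $u$ of the finite signed measure $\det\nabla u\dd x$ is zero. The first integral in \eqref{eq4.2} therefore vanishes.
\end{proof}

We recall the P\'olya--Szeg\H o inequality and its equality case \cite{BZ1988}. Let $w\in H^1(\R^2)$ be nonnegative, with symmetric decreasing rearrangement $w^*$. Then $\|\nabla w\|_2\ge\|\nabla w^*\|_2$. If equality holds and the set $\{0<w^*<\sup w^*,\ \nabla w^*=0\}$ has measure zero, then $w$ is a translate of $w^*$.

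\begin{proof}[Proof of Theorem~\ref{Thm1.1}(i)]
By Proposition~\ref{Prop2.3}, we have $0<h/\theta<1$, and $Q$ is strictly decreasing. Let $0<M(u)\le M(Q)$ and $v=|u|^*$. Define $\tau$ by \eqref{eq3.1}; here $t_-=-\infty$. For $\ell>0$, put
\[
n(\ell)=\frac1{4\pi}\int_{\{|u|>\ell\}}|u|^2 .
\]
Since $v$ is continuous for $r>0$ and tends to zero, $n(\ell)<h_\infty$. Set
\[
\eta(\ell)=\frac h\theta\bigl(h^{-1}(n(\ell))\bigr)\quad\text{if }\ell>0\text{ and }n(\ell)>0,
\]
and $\eta(\ell)=0$ otherwise. At a point where $\dot v(t)<0$, the set $\{v>v(t)\}$ is the disk of radius $e^t$, and $n(v(t))=h_v(t)$. Hence
\begin{equation}\label{eq4.3}
\eta(v(t))=\frac{h(\tau(t))}{\theta(\tau(t))}\qquad\text{whenever }\dot v(t)\ne0 .
\end{equation}

Apply Lemma~\ref{Lem4.1} with this $\eta$. The rearrangement of $G(|u|)$ is $G(v)$, so
\[
\Delta_1=\|\nabla G(|u|)\|_2^2-\|\nabla G(v)\|_2^2\ge0 .
\]
Let $\Delta_2\ge0$ be the last integral in \eqref{eq4.1}. Equimeasurability and integration by parts give
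\[
\frac12\int_{\R^2}\Psi(|u|)|u|^2=2\pi\int_\R\Psi(v)\dot h_v\dd t=-2\pi\int_\R2\eta(v)h_vv\dot v\dd t .
\]
The boundary terms vanish because $\Psi(v)\le v^2$, $v\to0$ at infinity, and $v^2h_v\le\frac12\int_0^rv^4s\dd s$. Therefore
\[
E_g(u)=\Delta_1+\Delta_2+2\pi\int_{-\infty}^{t_+}
\Bigl[(1-\eta(v)^2)\dot v^2-2\eta(v)h_vv\dot v-\frac g2r^2v^4\Bigr]\dd t .
\]
The terms containing $\eta(v)$ vanish where $\dot v=0$. By \eqref{eq4.3}, we may thus replace $\eta(v)$ by $h/\theta$ throughout. Since $h_v=h$,
\[
\Bigl(1-\frac{h^2}{\theta^2}\Bigr)\dot v^2-\frac{2h^2}\theta v\dot v
=\dot v^2+h^2v^2-\frac{h^2}{\theta^2}(\dot v+\theta v)^2 .
\]
Proposition~\ref{Prop3.1}, with $c=0$, now gives
\begin{equation}\label{eq4.4}
E_g(u)=\Delta_1+\Delta_2+2\pi\int_{-\infty}^{t_+}
\Bigl[\Bigl(1-\frac{h^2}{\theta^2}\Bigr)(\dot v+\theta v)^2+\frac{SH}{r^2}(\dot\tau-1)^2\Bigr]\dd t .
\end{equation}
Every term on the right is nonnegative, so $E_g(u)\ge0$.

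Suppose that $E_g(u)=0$. By Proposition~\ref{Prop3.1}, after a dilation we have $v=Q$. Then $\eta(Q(r))=h/\theta<1$. Hence $G$ is strictly increasing, and $G(Q)$ has a negative radial derivative for $r>0$. Since $\Delta_1=0$, the theorem of Brothers and Ziemer shows that $|u|=Q$ after a translation. Next, $\Delta_2=0$ gives
\[
J=\frac h\theta Q'e_\varphi=-\frac hrQe_\varphi=QA[u],\qquad e_\varphi=x^\perp/|x| .
\]
Thus $\Ima(\overline u\nabla u)=0$. The unimodular function $u/Q\in H^1_{\mathrm{loc}}$ has zero gradient and is constant. This proves \eqref{eq1.3}.

Conversely, the functions \eqref{eq1.3} are standing waves with zero energy. By Lemma~\ref{Lem3.2}, there is no other standing wave of mass at most $M(Q)$.
\end{proof}

\section{Nondegeneracy and the full linearized kernel}\label{Sec5}

We first work in $H^1_m$ and omit the factor $e^{im\varphi}$. Let $Z=Q+rQ'$. The function $\lambda Q(\lambda\,\cdot)$ is a critical point of $E_g+\lambda^2\omega M$. Differentiating at $\lambda=1$ gives
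\begin{equation}\label{eq5.1}
q[Z,f]=-2\omega\ip Qf,\qquad\ip QZ=0 .
\end{equation}
For a real radial $y$, put $F_y(r)=\int_0^rQ(s)y(s)s\dd s$. Then $F_Z=S/2=\dot h>0$. The next lemma gives the positivity of the Hessian in the variable of \cite{GY2026}.

\begin{lemma}\label{Lem5.1}
Let $y$ be real, with $e^{im\varphi}y\in H^1_m$ and $\ip Qy=0$. Then
\begin{equation}\label{eq5.2}
q[y]\ge2\pi\int_\R(H+c)Q^2k^2\dd t,\qquad k=\partial_t(F_y/F_Z).
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
v_\varepsilon=\bigl(1+\varepsilon^2M(y)/M(Q)\bigr)^{-1/2}(Q+\varepsilon y).
\]
Then $M(v_\varepsilon)=M(Q)$. Since $E_g(Q)=0$ and $Q$ is critical for $E_g+\omega M$, we have $E_g(v_\varepsilon)=\varepsilon^2q[y]+o(\varepsilon^2)$.

For each fixed $t$, the function $\tau_\varepsilon$ associated with $v_\varepsilon$ satisfies $\tau_\varepsilon=t+\varepsilon F_y/F_Z+O(\varepsilon^2)$. By \eqref{eq3.1} and \eqref{eq2.4},
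\[
\dot\tau_\varepsilon=1+\varepsilon\Bigl(\frac{2y}Q-2(1-\theta)\frac{F_y}{F_Z}\Bigr)+O(\varepsilon^2)
=1+\varepsilon k+O(\varepsilon^2).
\]
Drop the first square in \eqref{eq3.2}, divide by $\varepsilon^2$, and apply Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1.2}(ii)]
By part (i), $Q$ minimizes $E_g+\omega M$ at fixed mass. Thus $q\ge0$ on $Q^\perp$, and the Morse index is at most one. By \eqref{eq5.1}, $q[Z]=0$ and $q[Z,Q]\ne0$, so there is a negative direction.

The functional \eqref{eq2.1} is invariant under complex conjugation of $v$. Hence the real and imaginary parts $y$ and $iz$ of a kernel element both belong to the kernel. Equation \eqref{eq5.1} gives $\ip Qy=0$. Then \eqref{eq5.2} and \eqref{eq2.11} give $k=0$, so $y$ is a multiple of $Z$. Since $Z\notin\ker q$, we conclude that $y=0$.

For the imaginary part, expansion of the energy gives
\begin{equation}\label{eq5.3}
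q[iz]=\int_{\R^2}|\nabla z|^2+(r^{-2}X-gQ^2)z^2\ge\int_{\R^2}Q^2|\nabla(z/Q)|^2 .
\end{equation}
The last relation is an equality for $z\in C_c^\infty(\R^2\setminus\{0\})$, by the equation for $Q$. It extends as an inequality by density and lower semicontinuity. Hence $z$ is a multiple of $Q$. Conversely, $iQ\in\ker q$ by phase invariance.
\end{proof}

For the rest of this section, let $m=0$. Formula \eqref{eq5.3} then holds for every real $z\in H^1$, radial or not. Indeed, the term $\int A[u]\cdot\Ima(\overline u\nabla u)$ is odd in $\varepsilon$ at $u=Q+i\varepsilon z$, and the remaining nonlocal term depends only on $|u|^2=Q^2+\varepsilon^2z^2$.

\begin{lemma}\label{Lem5.2}
For $f\in C_c^\infty(\R^2\setminus\{0\};\C)$, put $\zeta=\Rea f/Q'$. Then
\begin{equation}\label{eq5.4}
q[f]\ge\int_{\R^2}\Bigl(1-\frac{h^2}{\theta^2}\Bigr)Q'^2
\Bigl(|\partial_r\zeta|^2+\frac{|\partial_\varphi\zeta|^2-\zeta^2}{r^2}\Bigr)\dd x .
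\end{equation}
\end{lemma}

\begin{proof}
Define $\eta(Q(r))=h/\theta$ for $r>0$, and $\eta=0$ outside $(0,Q(0))$. The function $\eta$ is smooth on $(0,Q(0))$ and smaller than one. With $G$ and $\Psi$ as in Lemma~\ref{Lem4.1}, define $\Phi$ by
\[
2\Phi(G(\ell))=\tfrac12\Psi(\ell)\ell^2-\tfrac g2\ell^4+\omega\ell^2 ,
\]
and put $I(w)=\int|\nabla w|^2+2\Phi(w)$. By \eqref{eq4.1},
\[
(E_g+\omega M)(u)\ge I(G(|u|)),
\]
with equality at $u=Q$.

Put $w_0=G(Q)$. On the support of $f$, the values of $Q$ lie in a compact subset of $(0,Q(0))$, where $G$ is a smooth diffeomorphism. Thus
\[
G(|Q+\varepsilon f|)=w_0+\varepsilon G'(Q)\Rea f+O(\varepsilon^2)\quad\text{in }C^1,
\]
with the perturbation supported in the support of $f$. The function
\[
\varepsilon\longmapsto(E_g+\omega M)(Q+\varepsilon f)-I(G(|Q+\varepsilon f|))
\]
is smooth near zero, nonnegative, and zero at $\varepsilon=0$. Its first derivative vanishes there for every $f$, so
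\[
-\Delta w_0+\Phi'(w_0)=0\qquad\text{in }\R^2\setminus\{0\}.
\]
Its second derivative is nonnegative. With $\psi=w_0'=G'(Q)Q'$, this gives
\[
q[f]\ge\int_{\R^2}|\nabla(\psi\zeta)|^2+\Phi''(w_0)\psi^2\zeta^2 .
\]
Differentiating the equation for $w_0$ yields $-\psi''-\psi'/r+\psi/r^2+\Phi''(w_0)\psi=0$. Test this against $\psi\zeta^2$ and use $\psi^2=(1-h^2/\theta^2)Q'^2$ to obtain \eqref{eq5.4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1.1}(ii)]
The Morse index is one by part (i) and \eqref{eq5.1}, exactly as in the equivariant case. The functions $iQ$ and $\partial_{x_j}Q$ belong to the kernel by phase and translation invariance.

Let $f\in\ker q$. Write $f=f_0+f_1$, where $f_0$ is the angular average of $f$. Since $q$ is rotation invariant, both parts belong to the kernel. By Theorem~\ref{Thm1.2}(ii), $f_0\in\R\,iQ$.

Approximate $f_1$ in $H^1$ by functions in $C_c^\infty(\R^2\setminus\{0\})$ with zero angular average. For such functions, Wirtinger's inequality shows that the integrand in \eqref{eq5.4} has a nonnegative integral over each circle. We may therefore restrict the integral to a compact annulus and pass to the limit. Since $q[f_1]=0$, the function $\Rea f_1/Q'$ is independent of $r$ and is a linear combination of $\cos\varphi$ and $\sin\varphi$. Hence
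\[
\Rea f_1\in\spanop\{\partial_{x_1}Q,\partial_{x_2}Q\}\subset\ker q .
\]
It follows that $i\Ima f_1\in\ker q$, and \eqref{eq5.3} shows that $\Ima f_1$ is a multiple of $Q$.
\end{proof}

\section{The sharp magnetic interpolation constant}\label{Sec6}

Let $m=0$. For a real radial $v\in H^1$, integration by parts in \eqref{eq2.1} gives the Bogomol'nyi identity
\begin{equation}\label{eq6.1}
E_g(v)=2\pi\int_\R\Bigl[(\dot v+h_vv)^2-\frac{g-1}2r^2v^4\Bigr]\dd t .
\end{equation}
The unique solution of $\dot v+h_vv=0$ with $v=1$ at $r=0$ is the Jackiw--Pi soliton $(1+r^2/8)^{-1}$. It belongs to $H^1$ and has mass $8\pi$.

\begin{proof}[Proof of Corollary~\ref{Cor1.3}]
By Theorem~\ref{Thm1.1}(i),
\begin{equation}\label{eq6.2}
E_g(u)<0\quad\Longrightarrow\quad M_g<M(u).
\end{equation}
Taking $u=Q_{g_1}$ with $g_1<g$ shows that $M_g$ is strictly decreasing. The Jackiw--Pi soliton gives $M_g<8\pi$. Every nonzero $u$ has negative energy for large $g$, so $M_g\to0$ as $g\to\infty$.

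Fix $g_0>1$. The derivative of $s\mapsto E_{g_0}(sQ_{g_0})$ at $s=1$ is $-2M_{g_0}<0$. For each $s>1$ close to one, we therefore have $E_g(sQ_{g_0})<0$ for all $g$ near $g_0$. By \eqref{eq6.2}, $\limsup_{g\to g_0}M_g\le M_{g_0}$.

Now let $g_n>1$ and $g_n\to g_0\ge1$. Let $u_n$ be the corresponding solutions from Proposition~\ref{Prop2.3}, with $u_n=1$ at $r=0$. Their parameters satisfy $0<\xi_n<g_n/2$, so we may assume that $\xi_n\to\xi_0$. Let $u$ solve the initial value problem of Section~\ref{Sec2} with parameters $(g_0,\xi_0)$. The local existence and continuation arguments given there remain valid for $g_0=1$. A zero of $u$ would be transversal and would produce a zero of $u_n$. Thus $u$ is positive for all $r$, and $u_n\to u$ locally in $C^1$. By Fatou's lemma,
\[
M(u)\le\liminf_{n\to\infty}M_{g_n}.
\]

If $g_0>1$, the inequality $H\ge0$ passes to the limit. Hence $\xi_0\notin\Acal\cup\Bcal$, and $M(u)=M_{g_0}$. This proves continuity of $M_g$.

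If $g_0=1$, use \eqref{eq6.1} together with $E_{g_n}(u_n)=0$, $u_n\le1$ and $M(u_n)<8\pi$. We obtain
\[
\int_\R(\dot u_n+h_{u_n}u_n)^2\dd t\le2(g_n-1)\longrightarrow0 .
\]
Thus $u$ is the Jackiw--Pi soliton, and $M_g\to8\pi$ as $g\downarrow1$. The first assertion follows.

Finally, let $M_g=4\pi\beta$ and $M(u)=1$. Then
\[
E_g(M_g^{1/2}u)=M_g\Bigl(\int_{\R^2}|(\nabla+4\pi i\beta A[u])u|^2-2\pi\beta g\int_{\R^2}|u|^4\Bigr).
\]
Theorem~\ref{Thm1.1}(i) gives the value of $\gamma_*(\beta)$ and all its optimizers.
\end{proof}

\end{document}
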